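\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\tr}{tr}

\title{Convex solutions to isotropic curvature flows\\ without a limit shape}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that an isotropic, strictly parabolic curvature flow can shrink a smooth closed strictly convex hypersurface to a point without any limit shape. For every odd dimension $n\geq 7$ and every degree of homogeneity $\beta\geq\frac12$, we construct such a flow with a solution whose rescalings run periodically through a circle of pairwise non-similar hypersurfaces. We also construct flows with non-round closed convex self-similar solutions. The speeds can be chosen to agree with a power of the Gauss curvature, or with any other given speed, outside an arbitrarily thin cone around the umbilical ray. For surfaces, in contrast, closed strictly convex self-similar solutions are round for every speed of degree at least one.
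\end{abstract}

\maketitle

\section{Introduction}

By a \emph{speed} we mean a smooth positive symmetric function $f$ on the cone $\{\kappa\in\R^n:\kappa_i>0\}$ which is homogeneous of degree one and satisfies $\partial f/\partial\kappa_i>0$. Given a speed and an exponent $\beta>0$, we consider closed strictly convex hypersurfaces $\Sigma_t\subset\R^{n+1}$ moving by
\begin{equation}\label{eq:flow}
\partial_t X=-f(\kappa)^\beta\,\nu,
\end{equation}
where $\kappa_1,\dots,\kappa_n>0$ are the principal curvatures and $\nu$ is the outer unit normal. The $\alpha$-Gauss curvature flow is the case $f=K^{1/n}$, $\beta=n\alpha$. A hypersurface shrinks self-similarly to the origin if and only if, after a dilation,
\begin{equation}\label{eq:shrinker}
f(\kappa)^\beta=\langle X,\nu\rangle. \tag{$*$}
\end{equation}

\medskip
In \cite{Fi} W. Firey proposed the Gauss curvature flow as a model for worn stones, and conjectured that every convex stone becomes round. B. Andrews \cite{A99} proved this for $n=2$. In higher dimensions, the rescaled flow converges to a self-similar solution by the works of P. Guan and L. Ni \cite{GN} and of Andrews, Guan and Ni \cite{AGN}. K. Choi and P. Daskalopoulos \cite{CD} showed that this solution is a sphere when $\frac1n<\alpha<1+\frac1n$, and with S. Brendle \cite{BCD} they reached all $\alpha>\frac1{n+2}$.

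\smallskip
The same conclusions hold for many other flows with $\beta\geq1$. For $\beta=1$, convergence to a round point was proved by G. Huisken \cite{H} for $f=H$, by B. Chow \cite{Ch} for $f=K^{1/n}$, and by Andrews \cite{A94,A07} for large classes of convex or concave speeds. For $\beta>1$, the method of \cite{CD,BCD} was extended in \cite{GLM,GLW} to show that solutions of \eqref{eq:shrinker} are round whenever $f$ is inverse concave. Recently, T. Luo, Y. Wei, R. Zhang and R. Zhou \cite{LWZZ} found a monotone entropy for the $\sigma_k$-curvature flows and proved convergence to a round point. Non-round closed convex self-similar solutions are known for certain exponents $\beta<1$; see \cite{An,A03,AR,Non}.

\smallskip
All of these roundness theorems concern speeds with some concavity property, and it is natural to ask whether isotropy and parabolicity alone would suffice. In several related problems they do. A. D. Aleksandrov \cite{Al} proved that closed convex solutions of $f(\kappa)=1$ are spheres for every speed, and Chow and R. Gulliver \cite{CG} used his reflection method for general expanding flows. For $n=2$ and $\beta=1$, Andrews \cite{A10} proved convergence to a round point for every speed. For $\beta>1$, Andrews and J. McCoy \cite{AM} needed no concavity for hypersurfaces that are sufficiently pinched in terms of $f$. There are flows which lose convexity or smoothness \cite{AMZ}, but these examples do not concern solutions that remain smooth and pinched until they vanish.

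\smallskip
In this work we show that the answer is negative, and that a limit shape need not even exist. We call a speed $f$ an \emph{$\eta$-modification} of a speed $f_0$ if
\[
f=f_0\quad\text{wherever }\kappa_{\max}\geq e^{\eta}\kappa_{\min},\qquad\quad e^{-2\eta}f_0\leq f\leq e^{2\eta}f_0\quad\text{everywhere}.
\]

\begin{theorem}[Solutions without a limit shape]\label{thm:periodic}
Let $n\geq7$ be odd, let $\beta\geq\frac12$ and $\eta>0$, and let $f_0$ be a speed with $f_0(1,\dots,1)=1$. Then there exist an $\eta$-modification $f$ of $f_0$, a number $\omega>0$, and a smooth family $\{M_s\}_{s\in\R/2\pi\mathbb Z}$ of closed strictly convex hypersurfaces, $\eta$-close to the unit sphere in $C^2$, such that
\begin{equation}\label{eq:rescaling}
\Sigma_t=e^{-\tau}M_{\omega\tau},\qquad t=-\frac{e^{-(1+\beta)\tau}}{1+\beta},\qquad\tau\in\R,
\end{equation}
solves \eqref{eq:flow}, and no two of the hypersurfaces $M_s$ are similar.
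\end{theorem}

Thus $\Sigma_t$ shrinks to a point at the same rate as a sphere, but its shape does not converge, even modulo rigid motions and dilations. Moreover, every scale invariant functional that is monotone along the flow is constant on $\Sigma_t$. So this flow admits no entropy formula that is strict except on self-similar solutions. To our knowledge, these are the first closed convex solutions of a strictly parabolic flow \eqref{eq:flow} that are periodic, but not stationary, up to similarity.

The construction starts from the failure of the uniqueness theorem of \cite{CD,BCD} for general speeds.

\begin{theorem}[Non-round self-similar solutions]\label{thm:shrinker}
Let $n,\beta,\eta,f_0$ be as in Theorem \ref{thm:periodic}. Then there is an $\eta$-modification $f$ of $f_0$ for which \eqref{eq:shrinker} has a smooth closed strictly convex solution that is not a sphere.
\end{theorem}

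Taking $f_0=K^{1/n}$, we see that Firey's conjecture is destroyed by uniformly small isotropic changes of the speed. Some restriction on the dimension in Theorem \ref{thm:shrinker} is necessary.

\begin{theorem}[Uniqueness for surfaces]\label{thm:surfaces}
If $n=2$ and $\beta\geq1$, then for every speed $f$ the only smooth closed strictly convex solution of \eqref{eq:shrinker} is a round sphere.
\end{theorem}

For $\beta=1$ this follows from \cite{A10}; see also \cite{Mc}.

\medskip
\textit{Discussion of the proof:} We choose the hypersurface first and the speed afterwards. A hypersurface solves \eqref{eq:shrinker} exactly when the vectors $\langle X,\nu\rangle^{-1/\beta}\kappa$ lie in the level set $\{f=1\}$. For this to be possible, no two of them may be ordered entry by entry. Proposition \ref{prop:extension} is a converse to this observation. This way of producing equations comes from the work of N. Nadirashvili and S. Vl\u adu\c t \cite{NV} on singular solutions of Hessian equations, and the use of isoparametric functions from their work with V. Tkachev \cite{NTV}. Our hypersurfaces are smooth and closed. They bound convex sets of $2\times N$ matrices defined by the singular values. The main point, proved in Section \ref{sec:shrinker}, is that a multiple eigenvalue in the middle of the spectrum can move in the direction opposite to the extreme ones.

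\smallskip
The solution of Theorem \ref{thm:shrinker} constrains $f$ only along a curve. In Section \ref{sec:modes} we use the remaining freedom to give the linearized equation three independent stationary solutions. In Section \ref{sec:periodic} we let the amplitudes of two of them run around a circle. The third one makes the curvature determine the position and the time on a small open set. We concentrate the error in the equation on this set, and absorb it into the speed. The idea of enlarging the kernel of a parabolic equation and then prescribing the dynamics on it is due to P. Pol\'a\v cik \cite{P}, who used it for semilinear equations with explicit dependence on the position. In our setting isotropy forbids such a dependence, and the third solution takes its place.

\smallskip
In Section \ref{sec:surfaces} we prove Theorem \ref{thm:surfaces} with the test function of \cite{CD,BCD}.

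\begin{remark}[What is not proved]
We do not settle the dimensions $3\leq n\leq6$ or the even dimensions $n\geq8$, and we do not claim that our solutions are stable. Our results also do not decide whether the flows by $H^\alpha$ or $\sigma_k^\alpha$ make every convex hypersurface round for all exponents of degree greater than one. They show that a proof must use more than isotropy and parabolicity.
\end{remark}

\section{Preliminaries}

\begin{notation}
The following conventions are in force through Section \ref{sec:periodic}.
\begin{enumerate}
\item We put $\gamma=1/\beta\in(0,2]$, $\one=(1,\dots,1)$ and $\osc x=\max x_i-\min x_i$. Two vectors $x,x'\in\R^n$ are \emph{comparable} if $x\leq x'$ or $x'\leq x$ entry by entry. Note that $x\leq x'$ persists when both vectors are rearranged in increasing order.

\item A function $G$ is \emph{equivariant} if $G(x+t\one)=G(x)+t$, and a set is a \emph{tube} if it is invariant under these translations. A smooth symmetric equivariant function $\Phi$ on $\R^n$ with $\partial_i\Phi>0$ is \emph{admissible}. The formula
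\[
\Phi(x)=-\log f(e^{-x_1},\dots,e^{-x_n})
\]
identifies speeds with admissible functions. The function corresponding to $f_0$ is $\Phi_0$, and $\Phi_0(0)=0$.

\item If $u$ is a support function on $S^n$, the eigenvalues of $\nabla^2u+ug$ are the principal radii $r_i=1/\kappa_i$. For $u$ depending also on $\tau$, we denote by $\sigma[u]\in\R^n$ the vector with entries
\[
\log r_i+\gamma\log(u-u_\tau),
\]
listed in increasing order. The hypersurfaces with support functions $e^{-\tau}u$, with $t$ as in \eqref{eq:rescaling}, solve \eqref{eq:flow} if and only if $u-u_\tau=f^\beta$, that is,
\begin{equation}\label{eq:log}
\Phi(\sigma[u])=0.
\end{equation}
For $u$ independent of $\tau$ this is \eqref{eq:shrinker}.

\item We write $n=2N-1$ with $N\geq4$, and identify $\R^{n+1}$ with the $2\times N$ matrices. A matrix $Z\in S^n$ has singular values $\cos\theta\geq\sin\theta$, where $\theta\in[0,\frac\pi4]$, and
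\[
2ZZ^T=I+\cos2\theta\begin{pmatrix}\cos\varphi&\sin\varphi\\ \sin\varphi&-\cos\varphi\end{pmatrix}.
\]
The functions invariant under the right action of $O(N)$ are the functions of $(\theta,\varphi)$.

\item For $1\leq j\leq4$ we put $c_j=\cot\big(\theta+(j-1)\frac\pi4\big)$. Then $c_j'=-1-c_j^2$, and for $0<\theta<\frac\pi4$,
\[
c_1>1>c_2>0>c_3=-\tan\theta>-1>c_4.
\]
We also put $d_1=d_3=0$, $d_2=1+c_2^2$, $d_4=1+c_4^2$, and $m_0=m_2=m_4=1$, $m_1=m_3=N-2$.
\end{enumerate}
\end{notation}

\begin{proposition}\label{prop:hessian}
Where $0<\theta<\frac\pi4$, the tangent space of $S^n$ is an orthogonal sum $E_0\oplus\dots\oplus E_4$ with $\dim E_j=m_j$ such that, for $\psi=\psi(\theta,\varphi)$ and a unit vector $e\in E_j$,
\begin{equation}\label{eq:hessian}
\nabla^2\psi(e,e)=\psi_{\theta\theta}\quad(j=0),\qquad\quad\nabla^2\psi(e,e)=c_j\psi_\theta+d_j\psi_{\varphi\varphi}\quad(1\leq j\leq4).
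\end{equation}
If $\psi$ depends only on $\theta$, then each $E_j$ consists of eigenvectors of $\nabla^2\psi$.
\end{proposition}

\begin{proof}
Let $e_{ik}$ be the matrix units. By symmetry we may take $Z=\cos\theta\,e_{11}+\sin\theta\,e_{22}$. These matrices lie on a great circle, whose tangent $\partial_\theta$ spans $E_0$. Let $E_1$ and $E_3$ be spanned by the $e_{2k}$ and by the $e_{1k}$ with $k\geq3$, respectively. Let $E_2$ and $E_4$ be spanned by $e_{12}-e_{21}$ and by $e_{12}+e_{21}$.

A unit vector $e\in E_j$, $j\geq1$, is tangent to a circle of radius $\sin(\theta+(j-1)\frac\pi4)$ which is an orbit of a one-parameter subgroup of $O(2)\times O(N)$. For $j=1,3$ the subgroup lies in $O(N)$, and $\varphi$ is constant on the orbit. For $j=2,4$ the orbit is $R_{\varphi/2}ZR_{\pm\varphi/2}$, where $R$ denotes a rotation of the first two coordinates, and $\varphi$ is the angle along it. As $\theta$ varies, these circles are parallels of a great $2$-sphere with meridian direction $\partial_\theta$. Hence $\nabla_e\partial_\theta=c_je$, and their curvature vector in $S^n$ is $-c_j\partial_\theta$. Both claims follow.
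\end{proof}

The next proposition will produce all of our speeds.

\begin{proposition}[Extension]\label{prop:extension}
There is $\eps_0=\eps_0(\Phi_0,\eta)>0$ with the following property. Let $\cC\subset(-\eps_0,\eps_0)^n$ be compact and invariant under permutations, and assume that
\begin{enumerate}
\item[(a)] no two distinct points of $\cC$ are comparable;
\item[(b)] near each of its points, $\cC$ is contained in a smooth hypersurface whose normal has positive entries.
\end{enumerate}
Then there is an admissible $\Phi$ which vanishes on $\cC$ and whose speed is an $\eta$-modification of $f_0$.

If in addition $G$ is a smooth symmetric equivariant function on an open tube containing $\cC$, with $G=0$ and $\partial_iG>0$ on $\cC$, then we may take $\Phi=G$ near $\cC$.
\end{proposition}

\begin{proof}
We first construct such a $G$. By (b), each $x\in\cC$ lies in an open tube carrying an equivariant function $G_x$ with positive partial derivatives which vanishes on $\cC$ near $x$. By (a), $\cC$ projects injectively to $\R^n/\R\one$. So, after shrinking the tube, $G_x$ vanishes at all points of $\cC$ in it. We patch the $G_x$ by a partition of unity on $\R^n/\R\one$ and average over permutations. Since the $G_x$ vanish on $\cC$, the result has positive partial derivatives on $\cC$.

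For $0<\lambda\leq\frac1n$, consider the subadditive function
\[
\rho_\lambda(v)=\lambda\sum v_i+(1-n\lambda)\max v_i=\max\Big\{a\cdot v:\ a_i\geq\lambda,\ \sum a_i=1\Big\}.
\]
Choose $\lambda_0>0$ with $\partial_i\Phi_0\geq2\lambda_0$ on the convex tube $\{\osc\leq2\eta\}$, and put $\eps_0=\lambda_0\eta/8$. Let $\cN$ be a closed tubular neighborhood of $\cC+\R\one$, so thin that $\osc\leq\eta/4$ and $|G-\Phi_0|\leq\lambda_0\eta/4$ on $\cN$. This is possible because $|\Phi_0|<\eps_0$ on $\cC$ and $\lambda_0\leq\frac12$. Put $\cN'=\{\eta/2\leq\osc\leq2\eta\}$, and define $G=\Phi_0$ on $\{\osc\geq\eta/2\}$. We claim that, if $\lambda\leq\lambda_0$ is small and $\cN$ is thin enough, then
\begin{equation}\label{eq:lipschitz}
G(x)-G(x')\leq\rho_\lambda(x-x')\qquad\text{for }x,x'\in\cN\cup\cN'.
\end{equation}
The function $\Phi_0$ satisfies this inequality with $\rho_{2\lambda_0}$, and $\rho_\lambda(v)\geq\rho_{2\lambda_0}(v)+\lambda_0\osc v$. This proves \eqref{eq:lipschitz} if both points lie in $\cN'$. It also proves it if exactly one does, since then $\osc(x-x')\geq\eta/4$.

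Suppose that \eqref{eq:lipschitz} fails for points $x_k,x_k'$ approaching $\cC+\R\one$ and for $\lambda_k\to0$. The inequality is unchanged when either point is translated along $\one$, so we may assume $x_k\to x\in\cC$ and $x_k'\to x'\in\cC$. In the limit $\max_i(x_i-x_i')\leq0$, so $x=x'$ by (a). But $\partial_iG\geq\lambda_k$ on a fixed ball around $x$ for large $k$, and then \eqref{eq:lipschitz} holds for $x_k,x_k'$. This proves the claim.

The function
\[
\tilde G(x)=\inf_{x'\in\cN\cup\cN'}\big(G(x')+\rho_\lambda(x-x')\big)
\]
agrees with $G$ on $\cN\cup\cN'$ and satisfies \eqref{eq:lipschitz} on all of $\R^n$. So it is equivariant, with $\partial_i\tilde G\geq\lambda$ almost everywhere. The same is true of its mollifications $\tilde G_\delta$. Let $\chi$ be a cutoff function, invariant under translation along $\one$, which equals $1$ near $\cC$ and on $\{\osc\geq\eta\}$ and is supported in the interior of $\cN\cup\{\osc\geq\eta/2\}$. On the support of $\nabla\chi$ we have $\tilde G_\delta\to G$ uniformly. Hence $\chi G+(1-\chi)\tilde G_\delta$ has positive partial derivatives for small $\delta$, and we let $\Phi$ be its average over permutations.

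Finally, $\Phi=\Phi_0$ on $\{\osc\geq\eta\}$. Both functions are $1$-Lipschitz for the maximum norm, so $|\Phi-\Phi_0|\leq2\eta$.
\end{proof}

\section{Non-round self-similar solutions}\label{sec:shrinker}

In this section we construct a support function $h=h(\theta)$ to which Proposition \ref{prop:extension} applies. Fix $0<\theta_1<\theta_2<\theta_3<\frac\pi4$ with
\begin{equation}\label{eq:angles}
2\tan\theta_3\leq\gamma/4,\qquad6\theta_1<\gamma(\theta_2-\theta_1).
\end{equation}
Choose a smooth function $y$ on $(0,\frac\pi4)$ which passes through the four cotangents in turn:
\begin{align*}
&y=c_1\ \text{near }0,&&c_2\leq y\leq c_1\ \text{on }(0,\theta_1],\\
&y=c_2\ \text{on }[\theta_1,\theta_2],&&c_3\leq y\leq c_2\ \text{on }[\theta_2,\theta_3],\\
&y=c_3\ \text{near }\theta_3,&&c_4\leq y\leq c_3\ \text{on }[\theta_3,\tfrac\pi4),\qquad y=c_4\ \text{near }\tfrac\pi4.
\end{align*}
Let $p>0$ solve $p'=yp$, and for small $\eps>0$ define
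\[
h(\theta)=1-\eps\int_0^\theta p.
\]
Near the two ends, $p$ is a positive multiple of $\sin\theta$ and of $\sin(\frac\pi4-\theta)$. So there $h$ is an affine function of the largest singular value and of the sum of the singular values, respectively. Therefore $h$ is smooth on $S^n$. By Proposition \ref{prop:hessian} its principal radii are
\begin{equation}\label{eq:radii}
r_0=h-\eps py,\qquad r_j=h-\eps pc_j\quad(1\leq j\leq4),
\end{equation}
with multiplicities $m_j$. As $\eps\to0$, both $h$ and the $r_j$ tend to $1$ uniformly. For $0<\theta<\frac\pi4$ we have $r_1<r_2<r_3<r_4$ and $r_1\leq r_0\leq r_4$.

We write $\sigma(\theta)=\sigma[h]$. Its entries are the numbers $\sigma_j=\log r_j+\gamma\log h$, and differentiating \eqref{eq:radii} gives
\begin{equation}\label{eq:derivative}
\sigma_j'=\eps p\Big(\frac{c_j(c_j-y)}{r_j}-\frac\gamma h\Big)\qquad(1\leq j\leq4).
\end{equation}

\begin{proposition}\label{prop:monotone}
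If $\eps$ is small, then the following hold.
\begin{enumerate}
\item[(i)] $\sigma_1'+\sigma_4'>0$ on $(0,\frac\pi4)$.
\item[(ii)] $\sigma_2'<0$ on $(0,\theta_2]$, and $\sigma_3'<0$ on $[\theta_1,\frac\pi4)$.
\item[(iii)] If $0\leq\theta<\theta'\leq\frac\pi4$, then $\sigma(\theta)$ and $\sigma(\theta')$ are not comparable.
\end{enumerate}
\end{proposition}

\begin{proof}
We have $c_1(c_1-y)\geq c_1-y\geq0$ and $c_4(c_4-y)\geq y-c_4\geq0$. Since $c_1-c_4\geq2\cot\frac\pi8>4\geq2\gamma$, we get (i) from \eqref{eq:derivative}.

On $(0,\theta_2]$ we have $y\geq c_2>0$, so $\sigma_2'<0$. On $[\theta_3,\frac\pi4)$ we have $y\leq c_3<0$, so $\sigma_3'<0$. The quantity $c_3(c_3-y)=\tan\theta\,(\tan\theta+y)$ is at most $2$ on $(0,\theta_1]$, and at most $2\tan\theta_3\leq\gamma/4$ on $[\theta_1,\theta_3]$. Hence
\begin{equation}\label{eq:sigma3}
\sigma_3'\leq3\eps p\quad\text{on }(0,\theta_1],\qquad\quad\sigma_3'\leq-\tfrac\gamma2\eps p\quad\text{on }[\theta_1,\theta_3].
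\end{equation}
This proves (ii).

The first and last entries of $\sigma$ are $\sigma_1$ and $\sigma_4$, and by (i) one of them is larger at $\theta'$ than at $\theta$. It remains to find an entry that is smaller at $\theta'$. On $[0,\theta_2]$ we have $\sigma_0\leq\sigma_2$, so the entry in position $N$ is $\sigma_2$. By (ii), this settles the case $\theta'\leq\theta_2$.

Let $\theta'>\theta_2$. The value $\sigma_3$ occupies the positions $N+1,\dots,2N-2$ if $\sigma_0\leq\sigma_3$, and the positions $N,\dots,2N-3$ otherwise. As $N\geq4$, the entry in position $N+1$ is always $\sigma_3$. If $\theta\geq\theta_1$, then $\sigma_3(\theta')<\sigma_3(\theta)$ by (ii). If $\theta<\theta_1$, we use that $p$ increases on $(0,\theta_2]$. Then \eqref{eq:sigma3} and \eqref{eq:angles} give
\[
\sigma_3(\theta')-\sigma_3(\theta)<\sigma_3(\theta_2)-\sigma_3(\theta)\leq\eps p(\theta_1)\big(3\theta_1-\tfrac\gamma2(\theta_2-\theta_1)\big)<0.\qedhere
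\]
\end{proof}

We now fix $\eps$ so small that Proposition \ref{prop:monotone} holds, that $\|h-1\|_{C^2}<\eta/2$, and that the set $\cC_0$ of all permutations of the vectors $\sigma(\theta)$ lies in $(-\eps_0,\eps_0)^n$.

\begin{proof}[Proof of Theorem \ref{thm:shrinker}]
We check the hypotheses of Proposition \ref{prop:extension} for $\cC_0$. Distinct permutations of one vector have the same sum, so they are not comparable. Thus (a) follows from Proposition \ref{prop:monotone}(iii).

To prove (b), fix $\theta_0$. Group the positions into \emph{blocks} on which the entries of $\sigma(\theta_0)$ are equal. By (iii) and compactness, the points of $\cC_0$ near $\sigma(\theta_0)$ are obtained from vectors $\sigma(\theta)$ with $\theta$ near $\theta_0$ by permutations within the blocks. Put $S(x)=\sum x_i$.

Suppose first that $0<\theta_0<\frac\pi4$. If $\sigma_0=\sigma_j$ at $\theta_0$, then $y=c_j$ there. By construction $y-c_j$ does not change sign near $\theta_0$, so $\sigma_0'=\sigma_j'$ at $\theta_0$. Thus all entries of a block have the same derivative. By (i) and (ii), there are blocks whose sums $S_+$ and $S_-$ have positive and negative derivative along the curve. Choose $A_\pm\geq0$ so that $\ell=S+A_+S_++A_-S_-$ has zero derivative along the curve at $\theta_0$. Near $\theta_0$ we can then write $\ell(\sigma)=q(S_+(\sigma))$, where $q$ is smooth and $q'$ vanishes at $S_+(\sigma(\theta_0))$. The hypersurface $\{\ell=q(S_+)\}$ has the required properties.

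Now let $\theta_0=0$. There are two blocks, formed by $\sigma_0,\sigma_1$ and by $\sigma_2,\sigma_3,\sigma_4$. Let $Q(x)=\sum(x_i-x_k)^2$, summed over pairs of positions in the second block. The formulas \eqref{eq:radii} extend smoothly across $\theta=0$, and replacing $\theta$ by $-\theta$ only exchanges $r_2$ and $r_4$. Hence $S(\sigma)$ and $Q(\sigma)$ are smooth even functions of $\theta$, and therefore smooth functions of $\theta^2$. Since $r_4-r_2$ vanishes exactly to first order, $Q(\sigma)$ has positive derivative with respect to $\theta^2$. So $S(\sigma)=q(Q(\sigma))$ for a smooth function $q$. As $\nabla Q=0$ at $\sigma(0)$, the hypersurface $\{S=q(Q)\}$ has normal $\one$ there.

The case $\theta_0=\frac\pi4$ is the same, using the block formed by $\sigma_1,\sigma_2,\sigma_3$. The reflection now exchanges $r_1$ and $r_3$, which have equal multiplicities.

Proposition \ref{prop:extension} gives an $\eta$-modification of $f_0$ for which $h$ solves \eqref{eq:log}. The hypersurface is not a sphere, because $r_1<r_4$.
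\end{proof}

\section{Neutral modes}\label{sec:modes}

We next change the speed, keeping $h$ as a solution, so that the linearized equation acquires a large kernel.

Let $\Phi$ be admissible and zero on $\cC_0$. The expression $\Phi(\sigma[u])$ is a smooth function of $(\nabla^2u,u,u_\tau)$. Its linearization at $h$ has the form
\[
\psi\longmapsto\cL\psi-\frac\gamma h\psi_\tau,
\]
where $\cL$ is a smooth elliptic operator on $S^n$ that commutes with $O(2)\times O(N)$. Let $a_j(\theta)$ be the partial derivative of $\Phi$ at $\sigma(\theta)$ with respect to an entry $\sigma_j$, and put $w_j=m_ja_j/r_j$. These \emph{weights} satisfy
\begin{equation}\label{eq:weights}
w_j>0,\qquad\sum_{j=0}^4w_jr_j=1,\qquad\sum_{j=0}^4w_jr_j\sigma_j'=0.
\end{equation}
By Proposition \ref{prop:hessian}, for $\psi=\psi(\theta,\varphi)$ we have
\begin{equation}\label{eq:operator}
\begin{gathered}
\cL\psi=w_0\psi_{\theta\theta}+B\psi_\theta+D\psi_{\varphi\varphi}+V\psi,\\
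B=\sum_{j=1}^4w_jc_j,\qquad D=w_2d_2+w_4d_4,\qquad V=\sum_{j=0}^4w_j\Big(1+\frac{\gamma r_j}h\Big).
\end{gathered}
\end{equation}
Fix an open interval $I\subset(0,\theta_1)$ on which $c_2<y<c_1$. On $I$ the five values $\sigma_j$ are distinct.

\begin{proposition}\label{prop:modes}
If $\theta_1$ was chosen small enough in terms of $\gamma$, then there is an admissible $\Phi_*$, zero on $\cC_0$, whose operator $\cL$ annihilates three smooth functions
\[
\psi_k=v_k(\theta)\cos k\varphi,\qquad k=0,1,2.
\]
Moreover, at some $\theta_*\in I$ the three vectors $(v_k,v_k',k^2v_k)$ are linearly independent.
\end{proposition}

\begin{proof}
\textit{Step 1: The weights can be prescribed.} Start from the function $\Phi$ of Section \ref{sec:shrinker}. Let $\tilde w_j$ be smooth functions which satisfy \eqref{eq:weights} and agree with $w_j$ outside a compact subset of $I$. Let $a(\theta),\tilde a(\theta)\in\R^n$ be the corresponding vectors of partial derivatives. Then $\tilde a-a$ is orthogonal to $\one$ and to $\sigma'$.

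The arc $\sigma(I)$ is embedded in $\R^n/\R\one$. Near it, choose a smooth function $\theta(x)$, invariant under translation along $\one$ and under permutations within the blocks, with $\theta(\sigma(\theta))=\theta$. Put
\[
G(x)=\Phi(x)+(\tilde a-a)(\theta(x))\cdot\big(x-\sigma(\theta(x))\big).
\]
We extend $G$ by symmetry, and by $\Phi$ near the rest of $\cC_0$. It vanishes on $\cC_0$ and has gradient $\tilde a$ on the arc. By the last part of Proposition \ref{prop:extension}, the $\tilde w_j$ are the weights of an admissible function that vanishes on $\cC_0$.

Multiplying all the weights by a positive function does not change the kernel of \eqref{eq:operator}. So we may ignore the second condition in \eqref{eq:weights}, and restore it at the end.

\smallskip
\textit{Step 2: Weights without drift.} Put $w_3=1$ and $w_4=2\theta$. Given $w_0\geq0$, determine $w_1$ and $w_2$ from
\begin{equation}\label{eq:system}
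\sum_{j=1}^4w_jc_j=0,\qquad\sum_{j=1}^4w_j(c_j^2-\gamma)=-w_0\,\frac{r_0\sigma_0'}{\eps p}.
\end{equation}
The determinant of this system is $(c_2-c_1)(c_1c_2+\gamma)\neq0$. The first equation says that $B=0$. By \eqref{eq:radii} and \eqref{eq:derivative}, the two equations together imply the last condition in \eqref{eq:weights}. The resulting $w_1,w_2,D,V$ are affine functions of $w_0$.

For $w_0=0$ they are analytic functions of $\theta$ that depend only on $\gamma$. We denote the last two by $D^0$ and $V^0=(1+\gamma)\sum w_j$. As $\theta\to0$,
\[
w_1\sim\gamma\theta^2,\qquad w_2\sim(3-\gamma)\theta,\qquad D^0\sim2(5-\gamma)\theta,\qquad V^0\to1+\gamma.
\]
We require $\theta_1$ to be so small that $w_1,w_2>0$ and $4D^0<V^0$ on $(0,\theta_1]$.

Fix a compact interval $J\subset I$. Choose $w_*>0$ so that $w_1,w_2>0$ near $J$ whenever $0\leq w_0\leq w_*$. By a cutoff, we join the weights with $w_0=w_*$ on $J$ to the original ones. This preserves \eqref{eq:weights}, and the weights outside $J$ are now fixed.

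The functions $1,\sqrt{1-z},\sqrt{1-4z}$ are linearly independent on every subinterval of $(0,\frac14)$, and $D^0/V^0$ is analytic and not constant. So there are smooth bump functions $\chi_0,\chi_1,\chi_2\geq0$, with disjoint supports in the interior of $J$, for which the matrix
\[
A_{ki}=\int_J\chi_i\sqrt{V^0-k^2D^0}\,d\theta\qquad(0\leq k,i\leq2)
\]
is invertible. For $\xi\in(0,\infty)^3$, we use on $J$ the weights given by
\[
\frac1{w_0}=\frac1{w_*}+\sum_i\xi_i^2\chi_i^2.
\]
On $J$, the equation $\cL(v\cos k\varphi)=0$ then becomes
\begin{equation}\label{eq:ode}
v''+\frac{V-k^2D}{w_0}\,v=0,\qquad\frac{V-k^2D}{w_0}=(V^0-k^2D^0)\sum_i\xi_i^2\chi_i^2+O(1),
\end{equation}
where $O(1)$ is bounded independently of $\xi$.

\smallskip
\textit{Step 3: Matching.} On each of the two smooth domains $\{\theta\leq\min J\}$ and $\{\theta\geq\max J\}$ in $S^n$, the operator $\cL$ annihilates a nonzero smooth function of the form $v(\theta)\cos k\varphi$. Indeed, by the Fredholm alternative in this invariant class of functions, either the Dirichlet problem with boundary value $\cos k\varphi$ is solvable, or the homogeneous problem has a nonzero solution. These outer solutions do not depend on $\xi$.

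Continue the left one across $J$ by \eqref{eq:ode}, and write $(v,v')=\varrho\,(\sin\Theta,\cos\Theta)$ with $\varrho>0$ and $\Theta$ continuous. Let $\Theta_k(\xi)$ be the value of $\Theta$ at the right end of $J$; it is continuous in $\xi$. The solution joins a multiple of the right outer solution exactly when $\Theta_k(\xi)$ lies in a certain fixed coset of $\pi\mathbb Z$.

Up to a bounded error, $\Theta_k/\pi$ is the number of zeros of $v$ in $J$. Sturm comparison of \eqref{eq:ode} with piecewise constant coefficients therefore shows that
\[
\lambda^{-1}(\Theta_0,\Theta_1,\Theta_2)(\lambda\xi)\longrightarrow A\xi\qquad\text{as }\lambda\to\infty,
\]
uniformly for $\xi\in[1,2]^3$. Since $A$ is invertible, the homotopy invariance of the Brouwer degree shows that the image of $[\lambda,2\lambda]^3$ under $(\Theta_0,\Theta_1,\Theta_2)$ contains a ball of radius $c\lambda$, with $c>0$ independent of $\lambda$. For large $\lambda$ this ball meets the required coset of $\pi\mathbb Z^3$. This gives $\psi_0,\psi_1,\psi_2$, and Step 1 gives $\Phi_*$.

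\smallskip
\textit{Step 4: Independence.} For large $\lambda$ the function $v_1$ has at least two zeros in $J$. Since $D>0$, Sturm's theorem gives a zero of $v_0$ strictly between two consecutive ones. Where no $v_k$ vanishes,
\[
\det\big(v_k,v_k',k^2v_k\big)_{k=0,1,2}=-v_0v_1v_2\Big(3\frac{v_0'}{v_0}-4\frac{v_1'}{v_1}+\frac{v_2'}{v_2}\Big).
\]
All zeros of the $v_k$ in $J$ are simple. So the bracket is unbounded near this zero of $v_0$, whether or not $v_2$ vanishes there. We take $\theta_*$ to be a nearby point.
\end{proof}

\section{Periodic solutions}\label{sec:periodic}

We fix $\Phi_*$, $\cL$, $\psi_k$ and $\theta_*$ as in Proposition \ref{prop:modes}. In this section all functions on $S^n$ are functions of $(\theta,\varphi)$ that are even in $\varphi$. This is invariance under a compact group of isometries, so it is preserved by our operators. We put $s=\omega\tau\in S^1=\R/2\pi\mathbb Z$ and
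\[
z=(\theta,\varphi,s)\in[0,\tfrac\pi4]\times[0,\pi]\times S^1.
\]

Let $u$ be close to $h$, and let $\theta$ be near $\theta_*$. The stabilizer $O(N-2)$ of a point preserves the multiplicities $N-2$. So $\sigma[u]$ has five distinct entries with multiplicities $m_j$, and depends smoothly on the derivatives of $u$. By \eqref{eq:hessian}, the derivative of $\sigma[h+\delta\psi_k]$ at $\delta=0$ has the form $\Xi_k(\theta)\cos k\varphi$ with $\Xi_k(\theta)\in\R^n$.

\begin{proposition}\label{prop:independent}
The vectors $\sigma',\Xi_0,\Xi_1,\Xi_2$ are linearly independent at $\theta_*$.
\end{proposition}

\begin{proof}
Keep only the entries of types $j=1,\dots,4$, and multiply the entry of type $j$ by $r_j$. By \eqref{eq:hessian}, \eqref{eq:radii} and \eqref{eq:derivative}, the vectors $\Xi_k$ and $\sigma'$ become
\[
(1+\gamma)v_k+\Big(v_k'-\frac{\gamma\eps p}hv_k\Big)c_j-k^2v_k\,d_j,\qquad\quad\eps p\Big(c_j^2+\Big(\frac{\gamma\eps p}h-y\Big)c_j-\gamma\Big).
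\]
In view of Proposition \ref{prop:modes}, it suffices to show that the vectors $(1),(c_j),(c_j^2),(d_j)$ are independent in $\R^4$. The first three are, since the $c_j$ are distinct. A nonzero quadratic polynomial that vanishes at $c_1$ and $c_3$ has opposite signs at $c_2$ and $c_4$. But $d_1=d_3=0$, while $d_2$ and $d_4$ are both positive. So $(d_j)$ is not in their span.
\end{proof}

We will perturb $h$ in the direction $\cos s\,\psi_0+\psi_1+\sin s\,\psi_2$. Accordingly, for small $\rho>0$ we put
\[
\Lambda=(\Lambda_0,\Lambda_1,\Lambda_2)=(\cos s,\ \cos\varphi,\ \sin s\cos2\varphi),\qquad U=\big\{|\theta-\theta_*|<\rho,\ |\varphi-\tfrac\pi2|<\tfrac\pi8\big\}.
\]

\begin{proposition}\label{prop:approximate}
Given a small $\rho>0$ and any $\mu>0$, there exist $\omega>0$, $\delta\in(0,\mu)$ and a smooth function $u$ on $S^n\times S^1$ such that the following hold.
\begin{enumerate}
\item[(i)] $\|u-h\|_{C^2}\leq\mu$ and $|\sigma[u]-\sigma(\theta)|\leq\mu$ everywhere.
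\item[(ii)] The error $\cE=\Phi_*(\sigma[u])$ has compact support in $U\times S^1$, and $\|\cE\|_{C^1}\leq\mu\delta$.
\item[(iii)] For $|\theta-\theta_*|\leq2\rho$ we have
\[
\sigma[u]=\sigma(\theta)+\delta\sum_{k=0}^2\Lambda_k(\varphi,s)\,\Xi_k(\theta)+\delta R,\qquad\|R\|_{C^1}\leq\mu.
\]
\end{enumerate}
Here $u_\tau=\omega u_s$, and the $C^1$ norms are taken in the variables $z$.
\end{proposition}

\begin{proof}
Let $\chi\geq0$ be a nonzero smooth function supported in $U$, and put $\cW=\chi\cdot\ker\cL^*$. By Aronszajn's theorem \cite{Ar}, a solution of $\cL^*\zeta=0$ that vanishes on an open set vanishes identically. So the form $\int\chi\zeta^2$ is positive definite on $\ker\cL^*$, and the finite dimensional space $\cW$ is a complement to the range of $\cL$.

Hence the map $(\zeta,E)\mapsto\cL\zeta-E$ from $C^{4,1/2}\times\cW$ to $C^{2,1/2}$ has a bounded right inverse, and so do its small perturbations. Put $\zeta_0=\psi_0-i\psi_2$. For small $\omega$ we obtain a complex-valued solution of
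\[
\Big(\cL-i\omega\frac\gamma h\Big)\zeta-E=i\omega\frac\gamma h\zeta_0,\qquad\|\zeta\|_{C^{4,1/2}}+\|E\|_{C^1}\leq C\omega.
\]
Let $P=\cL-\omega\frac\gamma h\partial_s$. The functions
\[
\psi^\omega=\psi_1+\operatorname{Re}\big(e^{is}(\zeta_0+\zeta)\big),\qquad E^\omega=\operatorname{Re}(e^{is}E)
\]
satisfy $P\psi^\omega=E^\omega$, and $\psi^\omega=\cos s\,\psi_0+\psi_1+\sin s\,\psi_2+O(\omega)$.

The spectrum of $\frac h\gamma\cL$ is discrete. Avoiding countably many values of $\omega$, we may assume that it contains no number $il\omega$ with $l\in\mathbb Z\setminus\{0\}$. By Schauder theory, $P$ is a Fredholm operator between the parabolic H\"older spaces of orders $4+\frac12$ and $2+\frac12$ on $S^n\times S^1$. Expanding in a Fourier series in $s$, we see that $\ker P^*=\ker\cL^*$. So $\cW$ is also a complement to the range of $P$.

The map $(u,E')\mapsto\Phi_*(\sigma[u])-E'$, with $E'\in\cW$, therefore has a surjective derivative with finite dimensional kernel at $(h,0)$. For small $\delta$, the implicit function theorem gives solutions of
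\[
\Phi_*(\sigma[u])=\delta E^\omega+E',\qquad u=h+\delta\psi^\omega+O(\delta^2),\qquad E'=O(\delta^2),
\]
where the constants depend on $\omega$. This is a parabolic equation for $u$ with smooth right hand side, so $u$ is smooth. We have
\[
\delta^{-1}\|\cE\|_{C^1}+\|R\|_{C^1}\leq C\omega+C_\omega\delta,
\]
with $C$ independent of $\omega$. We choose first $\omega$ and then $\delta$ small.
\end{proof}

It remains to absorb the error $\cE$ into the speed.

\begin{proof}[Proof of Theorem \ref{thm:periodic}]
Write $x(z)=\sigma[u](z)$. We claim that $\rho$ can be fixed so that, for all small $\mu$,
\begin{equation}\label{eq:separation}
|x(z)-x(z')|\geq c\,\delta\,|z-z'|\qquad\text{for }z\in U\times S^1\text{ and all }z',
\end{equation}
where $c>0$ does not depend on $\mu$.

Let $\Delta$ be the distance between $(\varphi,s)$ and $(\varphi',s')$. Since $|\varphi-\frac\pi2|<\frac\pi8$, we have $|\cos\varphi-\cos\varphi'|\geq c|\varphi-\varphi'|$ for all $\varphi'\in[0,\pi]$, and $|\cos2\varphi|\geq\frac12$. It follows that
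\[
|\Lambda(\varphi,s)-\Lambda(\varphi',s')|\geq c\Delta.
\]
If $|\theta'-\theta_*|\leq2\rho$, then by Proposition \ref{prop:approximate}(iii) the vector $x(z)-x(z')$ differs from
\[
(\theta-\theta')\,\sigma'(\theta_*)+\delta\sum_k\big(\Lambda_k(\varphi,s)-\Lambda_k(\varphi',s')\big)\,\Xi_k(\theta_*)
\]
by at most $C(\rho+\mu)(|\theta-\theta'|+\delta\Delta)$. By Proposition \ref{prop:independent}, the displayed vector has length at least $c(|\theta-\theta'|+\delta\Delta)$. These constants are independent of $\rho$ and $\mu$. So \eqref{eq:separation} holds in this case if $\rho$ and $\mu$ are small, and we now fix $\rho$. If $|\theta'-\theta_*|\geq2\rho$, then $|\sigma(\theta)-\sigma(\theta')|$ has a positive lower bound by Proposition \ref{prop:monotone}(iii), and \eqref{eq:separation} follows from Proposition \ref{prop:approximate}(i).

Let $\lambda>0$ be a lower bound for the partial derivatives of $\Phi_*$ on $[-\eps_0,\eps_0]^n$. By \eqref{eq:separation} and Proposition \ref{prop:approximate}(ii), for small $\mu$ we have
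\begin{equation}\label{eq:small}
|\Phi_*(x(z))-\Phi_*(x(z'))|\leq\tfrac\lambda2\,|x(z)-x(z')|\qquad\text{for all }z,z'.
\end{equation}
Indeed, the left side vanishes unless one of the two points lies in $U\times S^1$.

Let $\cC$ be the set of all permutations of the vectors $x(z)$. For small $\mu$ it lies in $(-\eps_0,\eps_0)^n$. We check the hypotheses of Proposition \ref{prop:extension}.

If two distinct points of $\cC$ were comparable, then their increasing rearrangements would be distinct and satisfy $x(z')\leq x(z)$. This gives $\Phi_*(x(z))-\Phi_*(x(z'))\geq\lambda|x(z)-x(z')|$, contrary to \eqref{eq:small}. So (a) holds.

Near a point which is not a permutation of a point of the compact set $x(\operatorname{supp}\cE)$, the set $\cC$ lies in $\{\Phi_*=0\}$. If $z\in\operatorname{supp}\cE$, then by \eqref{eq:separation} the set $\cC$ is a smoothly embedded $3$-manifold near $x(z)$. Permutations give no further branches there, because those that fix $x(z)$ also fix $x(z')$ for $z'$ near $z$. By \eqref{eq:small}, the component of $\nabla\Phi_*$ tangent to this manifold has length at most $\lambda/2$. So its normal component has positive entries, and the manifold lies in a hypersurface with this normal at $x(z)$. So (b) holds.

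We obtain an admissible $\Phi$ with $\Phi(\sigma[u])=0$, whose speed is an $\eta$-modification of $f_0$. Let $M_s$ be the hypersurface with support function $u(\cdot,s)$. For small $\mu$ it is strictly convex and $\eta$-close to the unit sphere, and by \eqref{eq:log} the family \eqref{eq:rescaling} solves \eqref{eq:flow}.

Finally, \eqref{eq:log} gives $\sigma[u]=\log r-\Phi(\log r)\one$, where $r$ is the increasing vector of principal radii. This expression is invariant under dilations. If $M_s$ and $M_{s'}$ are similar, then $x(\theta_*,\frac\pi2,s)=x(\theta',\varphi',s')$ for some $\theta',\varphi'$, and \eqref{eq:separation} gives $s=s'$.
\end{proof}

\section{Uniqueness for surfaces}\label{sec:surfaces}

In \cite{CD,BCD,GLW}, concavity of the speed controls the third order terms at a maximum of a test function. For surfaces these terms are determined by the equation and the first order condition, as Andrews observed for the flow in \cite{A10}. For the test function of \cite{CD} they turn out to involve the second derivative of the speed only in the radial direction.

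\begin{proof}[Proof of Theorem \ref{thm:surfaces}]
Let $u$ be the support function, and regard $F=f^\beta$ as a function of the Codazzi tensor $r=\nabla^2u+ug$. It is homogeneous of degree $-\beta$, and \eqref{eq:shrinker} reads $F(r)=u$. Put $a^{ij}=-\partial F/\partial r_{ij}$ and $L=a^{ij}\nabla_i\nabla_j$. We compute in an orthonormal frame in which $r=\operatorname{diag}(r_1,r_2)$ with $r_1\geq r_2$, and $a=\operatorname{diag}(a_1,a_2)$. Then $a_1r_1+a_2r_2=\beta u$. Differentiating the equation and commuting derivatives on $S^2$, we find
\begin{equation}\label{eq:identities}
\begin{aligned}
Lu&=\beta u-u\tr a,\\
L\tfrac12|X|^2&=a_1r_1^2+a_2r_2^2-\beta u^2-|\nabla u|^2,\\
Lr_{ii}&=\ddot F(\nabla_ir,\nabla_ir)+(\tr a-1)r_i-(\beta-1)u,
\end{aligned}
\end{equation}
where $|X|^2=u^2+|\nabla u|^2$. Let $b=1-\frac1\beta\in[0,1)$, and consider the continuous function
\[
w=ur_1-\tfrac b2|X|^2.
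\]

Where $r_1>r_2$, the function $w$ is smooth and $w_k=u\nabla_kr_1+(r_1-br_k)u_k$. Write $F_{ij}$ for the second derivatives of $F$ in the eigenvalues. By the Codazzi equations,
\begin{align*}
Lr_1&=Lr_{11}+\frac{2a_1(\nabla_2r_1)^2+2a_2(\nabla_1r_2)^2}{r_1-r_2},\\
\ddot F(\nabla_1r,\nabla_1r)&=F_{ij}\nabla_1r_i\nabla_1r_j+\frac{2(a_2-a_1)}{r_1-r_2}(\nabla_2r_1)^2.
\end{align*}
Combining these with \eqref{eq:identities} and dropping nonnegative terms, we get
\[
Lw\geq ba_2r_2(r_1-r_2)+I_1+I_2,
\]
where
\begin{align*}
I_1&=uF_{ij}\nabla_1r_i\nabla_1r_j+2a_1u_1\nabla_1r_1+bu_1^2,\\
I_2&=\frac{2a_2}{u(r_1-r_2)}\big(w_2-(r_1-br_2)u_2\big)\big(w_2-(1-b)r_2u_2\big).
\end{align*}
The formula for $w_1$ and the relation $a_1\nabla_1r_1+a_2\nabla_1r_2=-u_1$ give
\[
\nabla_1r_i=-\frac{u_1}{\beta u}\,r_i+O(|w_1|),\qquad i=1,2.
\]
Since $F_{ij}r_ir_j=\beta(\beta+1)u$ by homogeneity, it follows that
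\[
I_1=\frac{2a_2r_2}{\beta u}\,u_1^2+O(|w_1|).
\]
The term $I_2$ is negative only if $w_2$ lies between $(1-b)r_2u_2$ and $(r_1-br_2)u_2$. These numbers differ by $(r_1-r_2)u_2$, so in that case $|u_2|\leq C|w_2|$ and $I_2\geq-Cu_2^2$. Therefore $Lw\geq-C|\nabla w|$ at all non-umbilical points, with a uniform constant $C$.

Now suppose that a smooth function $\phi\geq w$ touches $w$ at an umbilical point. The function $\bar w=\frac12u\tr r-\frac b2|X|^2$ is smooth, and $0\leq\frac12u(r_1-r_2)\leq\phi-\bar w$. So the trace-free part of $r$ vanishes to second order at this point. The Codazzi equations give $\nabla r=0$, and then $\nabla u=0$. By \eqref{eq:identities}, $L\phi\geq L\bar w=0$ at this point.

Thus $Lw+C|\nabla w|\geq0$ on $S^2$ in the viscosity sense, and the strong maximum principle shows that $w$ is constant. On the open set of non-umbilical points, the formulas for $I_1$ and $I_2$ now force $\nabla u=0$, and hence $r=ug$. So this set is empty, and the surface is a round sphere.
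\end{proof}

\begin{thebibliography}{99}

\bibitem{Al} A. D. Aleksandrov, \emph{A characteristic property of spheres}, Ann. Mat. Pura Appl. 58 (1962).

\bibitem{An} K. Anada, \emph{Contraction of surfaces by harmonic mean curvature flows and nonuniqueness of their self-similar solutions}, Calc. Var. PDE 12 (2001).

\bibitem{A94} B. Andrews, \emph{Contraction of convex hypersurfaces in Euclidean space}, Calc. Var. PDE 2 (1994).

\bibitem{A99} B. Andrews, \emph{Gauss curvature flow: the fate of the rolling stones}, Invent. Math. 138 (1999).

\bibitem{A03} B. Andrews, \emph{Classification of limiting shapes for isotropic curve flows}, J. Amer. Math. Soc. 16 (2003).

\bibitem{A07} B. Andrews, \emph{Pinching estimates and motion of hypersurfaces by curvature functions}, J. Reine Angew. Math. 608 (2007).

\bibitem{A10} B. Andrews, \emph{Moving surfaces by non-concave curvature functions}, Calc. Var. PDE 39 (2010).

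\bibitem{AGN} B. Andrews, P. Guan and L. Ni, \emph{Flow by powers of the Gauss curvature}, Adv. Math. 299 (2016).

\bibitem{AM} B. Andrews and J. McCoy, \emph{Convex hypersurfaces with pinched principal curvatures and flow of convex hypersurfaces by high powers of curvature}, Trans. Amer. Math. Soc. 364 (2012).

\bibitem{AMZ} B. Andrews, J. McCoy and Y. Zheng, \emph{Contracting convex hypersurfaces by curvature}, Calc. Var. PDE 47 (2013).

\bibitem{AR} B. Andrews and D. Rajpal, \emph{Affine boosted Gauss curvature flow}, arXiv:2611.25390.

\bibitem{Ar} N. Aronszajn, \emph{A unique continuation theorem for solutions of elliptic partial differential equations or inequalities of second order}, J. Math. Pures Appl. 36 (1957).

\bibitem{BCD} S. Brendle, K. Choi and P. Daskalopoulos, \emph{Asymptotic behavior of flows by powers of the Gaussian curvature}, Acta Math. 219 (2017).

\bibitem{CD} K. Choi and P. Daskalopoulos, \emph{Uniqueness of closed self-similar solutions to the Gauss curvature flow}, arXiv:1609.05487.

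\bibitem{Ch} B. Chow, \emph{Deforming convex hypersurfaces by the $n$th root of the Gaussian curvature}, J. Differential Geom. 22 (1985).

\bibitem{CG} B. Chow and R. Gulliver, \emph{Aleksandrov reflection and nonlinear evolution equations, I: The $n$-sphere and $n$-ball}, Calc. Var. PDE 4 (1996).

\bibitem{Fi} W. J. Firey, \emph{Shapes of worn stones}, Mathematika 21 (1974).

\bibitem{GLM} S. Gao, H. Li and H. Ma, \emph{Uniqueness of closed self-similar solutions to $\sigma_k^\alpha$-curvature flow}, NoDEA 25 (2018).

\bibitem{GLW} S. Gao, H. Li and X. Wang, \emph{Self-similar solutions to fully nonlinear curvature flows by high powers of curvature}, J. Reine Angew. Math. 783 (2022).

\bibitem{GN} P. Guan and L. Ni, \emph{Entropy and a convergence theorem for Gauss curvature flow in high dimension}, J. Eur. Math. Soc. 19 (2017).

\bibitem{H} G. Huisken, \emph{Flow by mean curvature of convex surfaces into spheres}, J. Differential Geom. 20 (1984).

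\bibitem{LWZZ} T. Luo, Y. Wei, R. Zhang and R. Zhou, \emph{Entropy and round-point convergence for the $\sigma_k$-curvature flow}, arXiv:2611.03249.

\bibitem{Mc} J. McCoy, \emph{Self-similar solutions of fully nonlinear curvature flows}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 10 (2011).

\bibitem{NTV} N. Nadirashvili, V. Tkachev and S. Vl\u adu\c t, \emph{A non-classical solution to a Hessian equation from Cartan isoparametric cubic}, Adv. Math. 231 (2012).

\bibitem{NV} N. Nadirashvili and S. Vl\u adu\c t, \emph{Singular solutions of Hessian fully nonlinear elliptic equations}, Adv. Math. 228 (2011).

\bibitem{Non} \emph{Nonuniqueness of closed convex self-shrinkers of the flows by powers of the $r$-mean curvatures}, preprint, arXiv:2612.47567.

\bibitem{P} P. Pol\'a\v cik, \emph{High-dimensional $\omega$-limit sets and chaos in scalar parabolic equations}, J. Differential Equations 119 (1995).

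\end{thebibliography}

\end{document}
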